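\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\lk}{lk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\norm}[1]{\left\|#1\right\|}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Finitely presented Kazhdan kernels in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a group $Q$ is the quotient of a hyperbolic group $G$ by a finitely presented normal subgroup with property~$T$ if and only if $Q$ is of type $F_3$. One can take $G$ torsion-free and of dimension at most $3$.

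It follows that hyperbolic groups can contain finitely presented Kazhdan subgroups with infinite outer automorphism group. Such subgroups are not hyperbolic.

Finite presentability and property~$T$ are both obtained from one Dehn filling, along subgroups indexed by polynomials over a finite field.
\end{abstract}

\maketitle

\section{Introduction}

This paper gives a Rips construction whose kernel is at once Kazhdan and finitely presented, for every quotient for which this is possible.

Rips \cite{Rips} wrote every finitely presented group $Q$ as $G/N$ with $G$ a small cancellation group and $N$ finitely generated. Ollivier and Wise \cite{OW} used graphical small cancellation to give $N$ property~$T$. Their $G$ is $2$-dimensional, and for infinite $Q$ their $N$ is not finitely presented. We prove the following (section~\ref{sec:rips}). Recall that $Q$ is of type $F_n$ if it has a classifying space with finite $n$-skeleton.

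\begin{thm}\label{thm:main}
Let $Q$ be a group of type $F_3$ and let $2\leq p_0<\infty$. There is an exact sequence $1\to N\to G\to Q\to 1$ in which
\begin{enumerate}
\item $G$ is hyperbolic, torsion-free, and of geometric dimension at most $3$,
\item $N$ is infinite and finitely presented, and
\item $N$ has property~$T$. In fact, for $2\leq p\leq p_0$, every affine isometric action of $N$ on an $L^p$ space has a fixed point.
\end{enumerate}
Conversely, any quotient of a hyperbolic group by a finitely presented normal subgroup is of type $F_3$.
\end{thm}

The converse is a standard fact, recorded to show that the hypothesis is sharp. For infinite $Q$ the dimension cannot be lowered, as we will see. The bound $p_0$ cannot be removed, since $G$ acts properly on $\ell^p$ for some $p$ \cite{Yu}.

Paulin \cite{Paulin} showed that hyperbolic Kazhdan groups have finite outer automorphism groups. This fails for finitely presented subgroups of hyperbolic groups (section~\ref{sec:out}):

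\begin{thm}\label{thm:out}
Some torsion-free hyperbolic group has a finitely presented normal subgroup $N$ with property~$T$ such that $\Out(N)$ contains every finitely presented group. In particular $N$ is not hyperbolic.
\end{thm}

Without the $F_3$ hypothesis we get a relative statement (section~\ref{sec:rips}):

\begin{thm}\label{thm:rel}
For every finitely presented group $P$ there is a semidirect product $N\rtimes P$, with $N$ finitely presented and Kazhdan, which is hyperbolic relative to finitely many complements of $N$.
\end{thm}

The two conditions on the kernel have so far been studied separately. Belegradek and Osin \cite{BO} made $N$ a quotient of any given non-elementary hyperbolic group. Chifan, Ioana, Osin and Sun \cite{CIOS} realized each countable group as $\Out$ of an acylindrically hyperbolic Kazhdan group. Neither result provides finite presentability when the quotient is infinite. Cornulier \cite{Cornulier} answered a question of \cite{OW} with finitely presented Kazhdan groups having infinite $\Out$, but these contain $\Z^2$. On the other side, finitely presented non-hyperbolic kernels in hyperbolic groups go back to Brady \cite{Brady}, for $Q=\Z$. Later work treats free abelian quotients \cite{KLI}, higher finiteness properties \cite{LIP} and all dimensions $\geq3$ \cite{IMN}. We know of no earlier finitely presented Kazhdan subgroup of a hyperbolic group which is not itself hyperbolic.

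Our proof of property~$T$ descends from Gromov's randomly labelled expanders \cite{Gromov,Silberman}, which are the tool of \cite{OW}, and from the averaging argument of Naor and Silberman \cite{NS}. The difference is that the labelled object is not a graph to be killed. It is a complex whose fundamental group maps onto the quotient, and only a normal subgroup of this group is killed. This is what keeps the kernel finitely presented. We also use Bestvina--Brady Morse theory \cite{BB}, with a system of states and moves in the spirit of \cite{JNW}.

\section{Review of Dehn filling}\label{sec:filling}

A finite family of subgroups $H_f$ of $\Gamma$ is \emph{malnormal} if $H_f\cap gH_{f'}g^{-1}\neq1$ implies $f=f'$ and $g\in H_f$. A hyperbolic group is hyperbolic relative to any such family of quasiconvex subgroups \cite[Theorem~7.11]{Bowditch}. So the results of Osin \cite{Osin} and Sun \cite{Sun} give (1) and (2) below, respectively.

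\begin{prop}\label{prop:filling}
Let $(H_f)$ be a finite malnormal family of quasiconvex subgroups of a hyperbolic group $\Gamma$. There is a finite subset of $\Gamma\setminus\{1\}$ such that, whenever the subgroups $N_f\lhd H_f$ miss this set, the normal closure $\mathcal N$ of $\bigcup_f N_f$ satisfies:
\begin{enumerate}
\item The groups $H_f/N_f$ embed in $\Gamma/\mathcal N$, which is hyperbolic relative to them. In particular it is hyperbolic if they are.
\item $\mathcal N$ is the free product of the groups $tN_ft^{-1}$, where for each $f$ the element $t$ ranges over a suitable left transversal of $H_f\mathcal N$ in $\Gamma$.
\end{enumerate}
\end{prop}

\begin{rem}\label{rem:aspherical}
As in \cite{PS}, it follows that the double mapping cylinder of
\[
K(\Gamma,1)\leftarrow\bigsqcup\nolimits_f K(H_f,1)\to\bigsqcup\nolimits_f K(H_f/N_f,1)
\]
is aspherical. Indeed its universal cover is a $K(\mathcal N,1)$ with a contractible space attached along each $K(tN_ft^{-1},1)$, and this is acyclic by (2).
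\end{rem}

We write $FL^p$ for the fixed point property in Theorem~\ref{thm:main}. It passes to quotients and to subgroups of finite index \cite{BFGM}. For countable groups $FL^2$ is equivalent to property~$T$.

\section{The finitely presented $T$ Rips construction}\label{sec:rips}

We deduce the main theorem from two propositions, proved in sections~\ref{sec:cubes} and~\ref{sec:sheets}. The first one ignores property~$T$.

\begin{prop}\label{prop:A}
Every group of type $F_3$ is a quotient $U/M$, where $U$ is hyperbolic of geometric dimension at most $3$, and $M$ is non-trivial and finitely presented.
\end{prop}

\begin{prop}\label{prop:B}
Let $P$ be finitely presented and $2\leq p_0<\infty$. There are a hyperbolic group $\Gamma$ of geometric dimension at most $2$, epimorphisms $\Gamma\xrightarrow{\rho}H\xrightarrow{\pi}P$, and a finite malnormal family of at least two quasiconvex subgroups $H_f\subset\Gamma$, such that:
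\begin{enumerate}
\item $\rho$ maps each $H_f$ isomorphically onto $H$.
\item Each finite subset of $H\setminus\{1\}$ is missed by a finite index subgroup $H'\lhd H$ which satisfies $\pi(H')=P$ and has the following property. If $K_f\subset H_f$ is the copy of $K=H'\cap\ker\pi$, and $\bar\Gamma=\Gamma/\ncl{\bigcup_f K_f}$, then the kernel of $\bar\Gamma\to P$ is finitely presented and has $FL^p$ for $2\leq p\leq p_0$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Choose $H'$ so that Proposition~\ref{prop:filling} applies to the $K_f$. The kernel of $\bar\Gamma\to H/H'$ has finite index. It is therefore hyperbolic relative to finitely many conjugates of the copies of $H'/K$, and each of these maps isomorphically onto $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $Q=U/M$ as in Proposition~\ref{prop:A}. The fibre product $P=U\times_QU$ contains $M\times M$ with quotient $Q$, so it is finitely presented. Let $\pi_1,\pi_2:P\to U$ be the projections. Apply Proposition~\ref{prop:B} to $P$, choosing $H'$ so that its copies in the $H_f$ miss the finite set of Proposition~\ref{prop:filling}.

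Give each $f$ an index $i(f)\in\{1,2\}$, using both values. Let $N_f\lhd H_f$ be the copy of $H'\cap\ker(\pi_{i(f)}\circ\pi)$, and put $G_1=\Gamma/\ncl{\bigcup_f N_f}$. Each $H_f/N_f$ contains a copy of $U$ with finite index, so $G_1$ is hyperbolic. The map $\Gamma\to Q$ factors through $G_1$. Let $N_1$ be the kernel of $G_1\to Q$.

Since $K_f\subset N_f$, the group $G_1$ is a quotient of $\bar\Gamma$. Let $N_P\subset N_Q$ be the kernels of $\bar\Gamma\to P$ and $\bar\Gamma\to Q$. As $N_Q/N_P=M\times M$, the group $N_Q$ is finitely presented. The image $\bar N_f$ of $N_f$ in $N_Q$ is a quotient of $N_f/K_f\cong M$, hence finitely generated. It is normalized by the image of $H_f$, which maps onto $Q$. So $\bar N_f$ has the same normal closure in $N_Q$ as in $\bar\Gamma$. Thus $N_1$ is obtained from $N_Q$ by adding finitely many relations.

The images of the $\bar N_f$ generate $M\times M$, because both indices were used. Hence $N_P\to N_1$ is onto, and $N_1$ has $FL^p$ for $2\leq p\leq p_0$.

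Now let $G$ be the kernel of the map $G_1\to H/H'$ induced by $\rho$, and let $N=G\cap N_1$. These have finite index in $G_1$ and $N_1$. The group $G$ contains the copies of $U$ above. So it maps onto $Q$, and $N$ contains a copy of the infinite group $M$. The cover corresponding to $G$ of the space in Remark~\ref{rem:aspherical} is again a double mapping cylinder. Its pieces are classifying spaces for subgroups of $\Gamma$ on the left and in the middle, and for $U$ on the right. So $G$ has a classifying space of dimension at most $3$, and is torsion-free.

For the converse, hyperbolic groups are of type $F_3$, and the quotient of a group of type $F_3$ by a normal subgroup of type $F_2$ is of type $F_3$ \cite[\S7.2]{Geoghegan}.
\end{proof}

\section{Kazhdan subgroups with infinite outer automorphism group}\label{sec:out}

\begin{proof}[Proof of Theorem~\ref{thm:out}]
We argue as in \cite{OW}. In Theorem~\ref{thm:main} the group $N$ is infinite and Kazhdan, so it is not cyclic. Non-trivial elements of $G$ have cyclic centralizers, so $N$ has trivial centralizer. Hence $Q\to\Out(N)$ is injective. If $Q$ is infinite, then $N$ is not hyperbolic by \cite{Paulin}. It remains to take for $Q$ a group of type $F_3$ containing all finitely presented groups, which exists by \cite{BM}.
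\end{proof}

\begin{rem}
In a hyperbolic group of cohomological dimension at most $2$, finitely presented subgroups are hyperbolic \cite{Gersten}. So for infinite $Q$ no such group can serve as $G$ in Theorem~\ref{thm:main}. This rules out graphical $\frac16$ presentations.
\end{rem}

\section{A finite model of a complex}\label{sec:states}

Both propositions rest on the same device. We replace a finite complex $Y$ by a finite set with many commuting involutions. A complex lying over this set will then resemble a fibration over $Y$ with compact fibre, provided some conditions on its links hold.

\subsection{States and moves}
Let $Y$ be a finite connected flag complex with $v\geq2$ vertices, which we call \emph{colours}. Two colours are \emph{apart} if they are distinct and not adjacent. Put
\[
c=\frac1{4v},\qquad \eta=\frac{c^2}4,\qquad \delta=\frac{\eta}{12v^2}.
\]
By \cite{LPS}, for some $\Delta$ there are arbitrarily large $\Delta$-regular graphs whose averaging operator has norm at most $\delta^2$ on functions of mean zero. Fix such a graph. Its vertices are called \emph{sites}, and their number $n$ is taken large in terms of $v$ and $\Delta$. Put $R=5\Delta+1$.

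Given a colouring of the sites, an edge is \emph{bad} if the colours of its ends are apart. A \emph{state} is a colouring together with a set of exactly $\lfloor\eta\Delta n/2\rfloor$ \emph{marked} edges which includes all bad edges. So a state assigns a value to each \emph{coordinate}, meaning each site and each edge. Let $\Omega$ be the set of states.

A \emph{move} is given by a set of at most $R$ coordinates, its \emph{support}, and two assignments of values on the support. We require that they differ in the colour of exactly one site, and that replacing either by the other in a state always gives a state. The move acts on $\Omega$ as the involution which makes this exchange where possible and fixes the other states. We also allow the identity move, with empty support. Moves with disjoint supports are called \emph{disjoint}. They commute. A set of non-identity moves is \emph{ample} if any $10R^2$ or fewer coordinates are missed by the support of one of its members.

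\begin{defn}
Let $A'\subset\Omega$ and $h:\Omega\to\Z$. A move $m$ is \emph{good} at $\omega\in A'$ if $\omega'm\in A'$ and $h(\omega'm)<h(\omega')$ for every $\omega'\in A'$ which agrees with $\omega$ on the support of $m$ and differs from $\omega$ in the colours of at most three sites. A pair $(A',A)$ is \emph{descending} for $h$ if $A$ is a sublevel set of $h|_{A'}$ and the good moves at each $\omega\in A'\setminus A$ form an ample set.
\end{defn}

Let $p_a$ be the proportion of sites with colour $a$. For a non-empty set of colours $\sigma$, let $\Omega_\sigma$ consist of the states with $p_a\geq c$ for all $a\in\sigma$. For $\sigma\subset\tau$, let $\Omega_{\sigma,\tau}$ consist of the states in $\Omega_\sigma$ with $\sum_{a\notin\tau}p_a\leq\eta/6$.

\begin{lem}\label{lem:states}
If $\Omega_\sigma\neq\emptyset$ then $\sigma$ is a simplex of $Y$. For simplices $\sigma\subset\tau$ the pair $(\Omega_\sigma,\Omega_{\sigma,\tau})$ is descending. If $\tau\setminus\sigma$ is a single colour, so is $(\Omega_{\sigma,\tau},\Omega_{\tau,\tau})$.
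\end{lem}

\begin{proof}
Let $r_a$ be the proportion of sites whose colour is apart from $a$, let $\phi=\sum_ap_ar_a$, and let $\beta\leq\eta$ be the proportion of bad edges. The spectral bound gives $|\beta-\phi|\leq v\delta^2\leq\eta/6$. In particular $\phi\leq2\eta<2c^2$, so two colours of proportion at least $c$ are never apart. As $Y$ is flag, the first claim follows.

There are two ways to recolour a site by a move. If $\beta\leq\eta/2$, any site can be given any colour. We mark all edges at that site, taking the marks from at most $\Delta$ edges elsewhere which are marked but not bad. The support consists of these edges, the edges at the site, and all their ends. The number of spare marks is proportional to $n$, so they can be taken away from any bounded set of coordinates. For arbitrary $\beta$, a recolouring which does not increase the number of bad edges at the site is a move, since we may rearrange the marks on the edges at that site. So to get an ample set of good moves, it suffices to find a definite proportion of sites where a suitable recolouring is possible.

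For the second pair, write $\tau=\sigma\cup\{a\}$ and $h=-np_a$. On $\Omega_{\sigma,\tau}$ we have $\phi\leq\eta/3$, so $\beta\leq\eta/2$. If $p_a<c$ then some $b\in\sigma$ has $p_b\geq3c$, and any move changing a site from $b$ to $a$ is good.

For the first pair, let $h$ count the sites with colour outside $\tau$, and fix $a\in\sigma$. Any move changing such a site to $a$ is good. There are more than $\eta n/6$ such sites, which settles the case $\beta\leq\eta/2$. Suppose that $\beta>\eta/2$, so that $\phi\geq\eta/3$. We claim that some $u\notin\tau$ has
\[
p_u\geq\delta\qquad\text{and}\qquad r_u\geq r_a+\delta .
\]
Note that $r_a\leq\phi/c\leq c/2$. If $r_a\geq v\delta$, take $u$ apart from $a$ with $p_u\geq\delta$, and use $r_u\geq p_a\geq c$. Suppose $r_a<v\delta$. Of two colours that are apart, one lies outside $\tau$. Hence $\sum_{u\notin\tau}p_ur_u\geq\phi/2$, and some $u\notin\tau$ has $p_ur_u\geq2v\delta$. This proves the claim.

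As a function of the site, the proportion of neighbours with colour apart from $a$ has mean $r_a$ and variance at most $\delta^4$. The same holds for $u$. By Chebyshev's inequality, both functions are within $\delta/2$ of their means except at $8\delta^2n\leq\delta n/2$ sites or fewer. So at least $\delta n/2$ sites can be changed from $u$ to $a$ without increasing the number of bad edges.
\end{proof}

\subsection{Complexes over $\Omega$}
A \emph{complex over $\Omega$} is a finite connected complex $X$, whose cells are embedded products of simplices, with a state attached to each vertex. We require that two states in a cell differ in the colours of at most three sites. For $A\subset\Omega$ let $X[A]$ be the union of the cells all of whose states lie in $A$.

The subcomplexes $X[\Omega_a]$ cover $X$, because every state has a colour of proportion at least $4c$. Their intersections are the $X[\Omega_\sigma]$. So $X$ is homotopy equivalent to the homotopy colimit of the $X[\Omega_\sigma]$ over the simplices of $Y$. This gives a map $X\to Y$, compatible up to homotopy with cellular maps that preserve states.

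\begin{rem}\label{rem:onto}
Fix a set of marked edges, and let $\omega_a$ be the state with these marks and constant colour $a$. Fix a base colour $a_0$ and put $\omega_0=\omega_{a_0}$. Suppose that every sequence of moves from $\omega_0$ is followed by a path from the base vertex of $X$. Suppose also that, when the sequence returns to $\omega_0$, the path can be closed up without further change of state. Then $X[\Omega_\sigma]\neq\emptyset$ for each simplex $\sigma$, and $\pi_1X\to\pi_1Y$ is onto. Indeed, recolourings within a simplex create no bad edges. In particular, for an edge $ab$ of $Y$ we can pass from $\omega_a$ to $\omega_b$ one site at a time, and the corresponding path maps to $ab$.
\end{rem}

Given a descending pair $(A',A)$, order the vertices of $X[A']$ totally, so that $h$ is non-decreasing. The \emph{descending link} of a vertex $x$ with state outside $A$ is the part of its link given by the cells of $X[A']$ whose last vertex is $x$. Up to homotopy, adding the vertices in order amounts to coning off these links \cite{BB}. So if they are all $(k-1)$-connected, then $X[A]\to X[A']$ is $k$-connected.

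Suppose that this holds for all the pairs in Lemma~\ref{lem:states}. If $\sigma$ is a facet of $\tau$, then $X[\Omega_{\tau,\tau}]$ maps to both $X[\Omega_\tau]$ and $X[\Omega_\sigma]$ by $k$-connected maps. It follows that
\begin{equation}\label{eq:local}
X[\Omega_\tau]\to X[\Omega_\sigma]\text{ is $k$-connected for all simplices }\sigma\subset\tau .
\end{equation}
The next lemma turns this into information about the kernel.

\begin{lem}\label{lem:fibre}
Let $(X_\sigma)$ be a diagram of non-empty complexes indexed by the simplices of $Y$, with maps $X_\tau\to X_\sigma$ for $\sigma\subset\tau$. Suppose that its homotopy colimit $X$ is connected, and that $\pi_1X\to\pi_1Y$ is onto, with kernel $N$.
\begin{enumerate}
\item If the maps are $1$-connected, then each $X_\sigma$ is connected and $\pi_1X_\sigma\to N$ is onto.
\item If the maps are $2$-connected and $\pi_2X\to\pi_2Y$ is onto, then $\pi_1X_\sigma\cong N$.
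\end{enumerate}
\end{lem}

\begin{proof}
The sets $\pi_0X_\sigma$ define a connected cover of $Y$ through which $X\to Y$ factors, so this cover is trivial. By van Kampen's theorem, $N$ is the normal closure of the images of the $\pi_1X_\sigma$. The maps of the diagram are onto on $\pi_1$, so transport along any path of $X$ carries these images onto one another. Hence they are all equal to $N$.

For (2), replace each $X_\sigma$ by the classifying space of its fundamental groupoid. This does not change $\pi_1$ of the homotopy colimit, and it turns the maps into homotopy equivalences. The homotopy fibre over $Y$ is now a $K(\pi_1X_\sigma,1)$ \cite[\S1]{Quillen}. The boundary map $\pi_2Y\to\pi_1X_\sigma$ vanishes by hypothesis.
\end{proof}

\section{A hyperbolic group with finitely presented kernel}\label{sec:cubes}

We now prove Proposition~\ref{prop:A}. Vertices of links will be called \emph{germs}.

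\begin{lem}\label{lem:cubes}
There is a finite connected nonpositively curved cube complex $X_3$, with embedded cubes and hyperbolic fundamental group, in which each hyperplane has a \emph{level} in $\{1,2,3\}$ and is labelled by a move, such that:
\begin{enumerate}
\item Crossing hyperplanes have distinct levels and disjoint labels.
\item Let $x$ be a vertex and $i$ a level. Let $\varsigma$ be a possibly empty simplex of germs at $x$ of levels $>i$, and let $m$ be a move disjoint from the labels of $\varsigma$. Then some germ at $x$ of level $i$ and label $m$ is adjacent to all of $\varsigma$, and to every germ of level $<i$ whose label is disjoint from $m$.
\item The base vertex lies in a $\pi_1$-injective subgraph which has an edge of every label at each of its vertices. The edges of this subgraph labelled by the identity connect all its vertices and contain a cycle.
\end{enumerate}
\end{lem}

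\begin{proof}
We build complexes $X_k$ with levels $1,\dots,k$, starting from a point $X_0$.

\emph{The shape of $X_k$.} We will choose a connected finite cover $X''$ of $X_{k-1}$, a finite simple directed graph $\Theta_k$, and a locally convex subcomplex $C_e\subset X''$ for each edge $e$ of $\Theta_k$. Then
\[
X_k=\big(X''\times\Theta_k^{(0)}\big)\cup\bigcup\nolimits_e\,(C_e\times e)\ \subset\ X''\times\Theta_k .
\]
This is a graph of spaces glued by local isometries, so it is nonpositively curved. The new edges have level $k$. The edges of $\Theta_k$ will come in \emph{triples}. The three edges in a triple $t$ are numbered $1,2,3$, and they share their source $\theta_t$, their label, and their subcomplex $C_t$.

There is a locally injective map $X_k\to\Theta_1\times\dots\times\Theta_k$, so each edge of $X_k$ lies over an edge of some $\Theta_i$. There are also projections $X_k\to X_i$. For a triple $t$ of $\Theta_i$, the preimage of $C_t\times\theta_t$ in $X_k$, or in any cover of $X_k$, is locally convex. Call its components the \emph{fans} of $t$. For a hyperplane over an edge of $t$, the sources of its dual edges lie in one fan, to which we say it \emph{belongs}. We need two facts about fans.

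First, the germs at a vertex which lie over a given triple belong to a single fan. Indeed they are either all outgoing, or there is just one of them.

Second, a geodesic in the universal cover crosses at most two hyperplanes belonging to a given fan. These hyperplanes are disjoint, as they have the same level. The fan meets all their carriers and is crossed by none of them, so none of them separates two others.

\emph{The candidates for $C_e$.} A $CAT(0)$ cube complex is hyperbolic if and only if, for some $w$, it contains no subcomplex $[0,w]^2$ which is isometrically embedded for the combinatorial metric \cite[Theorem~3.1]{Genevois}. Let $w\geq1$ be such a number for the universal cover $\widetilde X$ of $X_{k-1}$. Quasiconvex subgroups of $\pi_1X_{k-1}$ are separable \cite{Agol,HW}. So there is a finite cover $X^\circ$ of $X_{k-1}$ in which distinct hyperplanes of $\widetilde X$ within distance $w$ have distinct images. Given $\ell$, there is likewise a finite cover $X'$ of $X^\circ$ in which distinct fans of $\widetilde X$ within distance $\ell$ have distinct images. Let $X''$ be the mod $2$ homology cover of $X'$, with base vertex $x_0$.

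A \emph{sample} is a function $\xi$ from the fans of $X'$ to $\Z/4$. A \emph{shift} is a function $\zeta$ from the triples of $\Theta_1,\dots,\Theta_{k-1}$ to $\Z/4$. Given $\xi$, $\zeta$ and a move $m$, we \emph{delete} the following hyperplanes of $X'$:
\begin{itemize}
\item those whose label is not disjoint from $m$;
\item for each fan $F$ of a triple $t$, those belonging to $F$ which lie over the edge of $t$ numbered $\xi(F)+\zeta(t)$. There are none if this number is $0$.
\end{itemize}
The \emph{parity} of a vertex $x$ of $X''$ is a vector with one entry in $\Z/2$ for each hyperplane of $X^\circ$. The entry counts how often a path from $x_0$ to $x$ crosses deleted hyperplanes lying over that hyperplane. For such a vector $\kappa$, let $C(\xi,m,\zeta,\kappa)\subset X''$ consist of the cubes which cross no deleted hyperplane and whose vertices have parity $\kappa$. It is locally convex. Moreover:
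\begin{equation}\label{eq:far}
\text{distinct components of its preimage in $\widetilde X$ are at distance $>w$.}
\end{equation}
Indeed, a geodesic of length at most $w$ crosses each hyperplane of $X^\circ$ at most once. So if its ends have equal parity, it crosses no deleted hyperplane.

\emph{The graph $\Theta_k$.} Let $d$ be three times the number of choices of $(m,\zeta,\kappa)$. The key point is that $d$ does not depend on $\ell$. The matrices $g_1=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $g_2=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ generate a free group. So $g_1^{d-1}$ and the $g_1^jg_2g_1^{-j}$, for $0\leq j<d-1$, freely generate a group of rank $d$. Let $\Theta_k$ be the Cayley graph of $SL_2$ over a large prime field for these $d$ generators. Its girth is at least $\epsilon\log|\Theta_k|$, with $\epsilon>0$ depending only on $d$ \cite{Margulis}.

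Assign three generators to each $(m,\zeta,\kappa)$. Do this so that $g_1^{d-1}$ and $g_2$, which already generate the finite group, have $m$ the identity and $\kappa=0$. Choose independent uniform samples $\xi_\theta$ at the vertices of $\Theta_k$. The three edges leaving $\theta$ with data $(m,\zeta,\kappa)$ form a triple, with label $m$ and subcomplex $C(\xi_\theta,m,\zeta,\kappa)$.

\emph{Properties (1)--(3).} Property (1) holds by construction. The edges with $\kappa=0$ give a subgraph of $x_0\times\Theta_k$ as in (3). In particular $X_k$ is connected.

For (2) we show inductively that there are at least $3-|\varsigma|$ suitable germs, all outgoing and over the same triple. Suppose $i=k$ and consider the vertex $(x,\theta)$. By the first fact on fans, there is a shift with $\xi_\theta(F)+\zeta(t)=0$ for all fans to which a germ at $x$ belongs. Take this $\zeta$, and let $\kappa$ be the parity of $x$. Suppose $i<k$, and apply the inductive hypothesis to the part of $\varsigma$ below level $k$. If $\varsigma$ has a germ of level $k$, its subcomplex omits at most one of the germs so obtained, since they belong to one fan.

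\emph{Hyperbolicity.} Let $\gamma$ be a geodesic of length $\ell$ in $\widetilde X$. Say that a vertex $\theta$ \emph{accepts} $\gamma$ if, for $\xi_\theta$ and some $(m,\zeta)$, no hyperplane crossed by $\gamma$ is deleted. These hyperplanes belong to at least $\ell/2$ distinct fans of $X'$. So the probability of acceptance is at most $d(3/4)^{\ell/2}$.

Let $s$ be the largest integer with $2s$ less than the girth of $\Theta_k$. The edges of a reduced path of length $2s$ have at least $s$ distinct sources. Let $c_\ell$ be the number of geodesics $\gamma$ modulo $\pi_1X'$. The probability that all the sources along some such path accept the same $\gamma$ is at most
\[
c_\ell\, e^{(2s+2)/\epsilon}\,(2d)^{2s}\big(d(3/4)^{\ell/2}\big)^s .
\]
Fix $\ell$ with $4d^3e^{2/\epsilon}(3/4)^{\ell/2}<1$. For a large enough prime the probability is less than $1$, and we fix samples for which this event does not occur.

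Suppose that $\widetilde X_k$ contains an isometrically embedded square of side $\max(\ell,2sw)$. Edges of level $k$ occur in at most one of its two directions, say the horizontal one. Along the bottom side, any run of edges of lower level has length less than $w$, since vertex spaces are copies of $\widetilde X$. So the bottom side has at least $2s$ edges of level $k$. Their images form a reduced path in $\Theta_k$, for otherwise by \eqref{eq:far} the bottom side would cross a hyperplane twice. The vertical segments project to geodesics of $\widetilde X$ which all cross the same hyperplanes, and a segment next to an edge over $e$ maps into $C_e$. So all the sources along this path accept the same $\gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:A}]
As $Q$ is of type $F_3$, we can choose $Y$ with $\pi_1Y=Q$ and $\pi_2Y=0$. By Lemma~\ref{lem:cubes}(1), the labels define an action of $\pi_1X_3$ on $\Omega$. Let $X$ be the connected finite cover given by the stabilizer of $\omega_0$, and let $U=\pi_1X$. Then $X$ is a complex over $\Omega$ of dimension at most $3$, in which an edge labelled $m$ changes the state by $m$. By Lemma~\ref{lem:cubes}(3) and Remark~\ref{rem:onto}, the map $U\to Q$ is onto and has non-trivial kernel. By \eqref{eq:local} and Lemma~\ref{lem:fibre}(2), it remains to show that each descending link $D$ is simply connected.

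The definition of a good move gives the following. If $\varsigma$ is a possibly empty simplex of $D$, and $e$ is a germ with good label adjacent to all of $\varsigma$, then $\varsigma\cup\{e\}$ is a simplex of $D$.

Let $\varsigma$ be a simplex of $D$ with levels $>i$, and let $\cM$ be a set of at most $(3-i)(2R+1)$ moves. Let $D_i(\varsigma,\cM)$ be the subcomplex of $\lk_D(\varsigma)$ spanned by the germs of level $\leq i$ whose labels are disjoint from all members of $\cM$. We show by induction that it is $(i-2)$-connected. This suffices, as $D=D_3(\emptyset,\emptyset)$.

By ampleness there are pairwise disjoint good moves $m_1,\dots,m_{2R+1}$ which are disjoint from $\cM$ and from the labels of $\varsigma$. Lemma~\ref{lem:cubes}(2) gives germs $e_j$ of level $i$ with these labels. They lie in $D_i(\varsigma,\cM)$, which settles the case $i=1$.

For $i>1$, the complex $D_i(\varsigma,\cM)$ contains the cones $e_j*D_{i-1}(\varsigma,\cM\cup\{m_j\})$. Any intersection of two or more of them is $(i-3)$-connected by induction. So their union is $(i-2)$-connected by the nerve lemma. This union contains $D_{i-1}(\varsigma,\cM)$, because the labels of a simplex there involve at most $2R$ coordinates. Each remaining germ $e$ has level $i$. It is attached as a cone over $D_{i-1}(\varsigma\cup\{e\},\cM)$, which is $(i-3)$-connected, and this preserves $(i-2)$-connectivity.
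\end{proof}

\section{A building with many sheets}\label{sec:sheets}

This section proves Proposition~\ref{prop:B}. Choose $Y$ with $\pi_1Y=P$, and let $\Omega$ be as in section~\ref{sec:states}.

\subsection{A graph product}
Take two copies of the set of moves, of \emph{types} $1$ and $2$, and join disjoint moves of opposite types. Give the edges of this graph distinct powers of $2$ as voltages, and let $L$ be the resulting cyclic cover modulo a large prime. Each vertex $s$ of $L$ has a type and a move $m_s$. Every $4$-cycle downstairs has non-zero voltage, so $L$ has no $4$-cycles.

If $J$ is an ample set of moves, the subgraph downstairs spanned by $J$ is connected and contains a $4$-cycle. So its preimage $L_J$ is connected. Also, every vertex of $L$ has a neighbour in $L_J$.

Let $W_0$ be the graph product over $L$ of copies $A_s=\langle\alpha_s,\alpha'_s\rangle$ of $A_0=(\Z/2)^2$. It is a right-angled Coxeter group whose defining graph has no induced squares, so it is hyperbolic by Moussong's theorem \cite{Davis}. We take as generators all \emph{syllables}, that is, all non-trivial elements of the $A_s$. Recall that reduced words are geodesic, and that two reduced words for the same element differ by exchanges of consecutive syllables at adjacent vertices of $L$.

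Let $W_0$ act on the right on $\Omega\times A_0^2$. On $\Omega$, the element $\alpha_s$ acts by $m_s$ and $\alpha'_s$ acts trivially. If $s$ has type $t$, then $A_s$ translates the $t$-th factor $A_0$. Let $\cC_0$ be the orbit of $(\omega_0,1,1)$ and $H_0$ the stabilizer of this point.

Fill in the Cayley graph of $W_0$ with a simplex for each coset of each $A_s$, and a product of two simplices for each coset of each $A_s\times A_{s'}$ with $s,s'$ adjacent. The result is simply connected. Since these finite groups act freely on $\cC_0$, the group $H_0$ acts freely on this complex. So any finite transitive $W_0$-set $\cC$ mapping to $\cC_0$ is the vertex set of a quotient $X(\cC)$. It is a complex over $\Omega$, and its fundamental group is a point stabilizer.

\begin{lem}\label{lem:conn}
All descending links of $X(\cC)$ are connected.
\end{lem}

\begin{proof}
Let $J$ be the set of good moves. The germs $\alpha_s$ with $s\in L_J$ span a copy of $L_J$ in the descending link. Any other descending germ lies over a vertex $s'$ of $L$. It is joined in the descending link to $\alpha_s$, for any neighbour $s\in L_J$ of $s'$.
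\end{proof}

Remark~\ref{rem:onto} applies to $X(\cC_0)$, because the vertices of $L$ carrying the identity move can reset the coordinates in $A_0^2$. So we have an epimorphism $\pi:H_0\to P$. By Lemma~\ref{lem:fibre}(1), the complex $X(\cC_0)[\Omega_{a_0}]$ is connected and its fundamental group maps onto $K_0=\ker\pi$. Thus $K_0$ is finitely generated. It is infinite, since it contains a finite index subgroup of $\langle\alpha'_s:s\in L\rangle$.

In the Cayley graph of $W_0$, consider the subgraph spanned by the elements with state in $\Omega_{a_0}$, and let $B$ be its component containing $1$. Then $K_0$ acts on $B$ with finite quotient.

\subsection{Congruence covers}
Consider the Tits representation of $W_0$, which is faithful and integral. Its bilinear form has matrix $I-\Lambda\otimes\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$, where $\Lambda$ is the adjacency matrix of the complement of $L$. The eigenvalues have the form $1-2\lambda$ with $\lambda$ an algebraic integer, so the form is non-degenerate. It is indefinite and $W_0$ is irreducible, because each side of $L$ has at least three vertices and $L$ is not complete bipartite. By \cite{BdlH}, $W_0$ is therefore Zariski dense in the orthogonal group.

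Elements of $H_0$ are products of an even number of reflections in vectors of norm $1$. The special orthogonal group is almost simple, so the infinite normal subgroup $K_0$ of $H_0$ is Zariski dense in it. Write $H_0(q)$ and $K_0(q)$ for the kernels of reduction mod $q$. For square-free $q$ with large prime factors, we use two facts.
\begin{itemize}
\item By strong approximation \cite{Nori} (see \cite[\S3]{SGV}), the reduction of $K_0$ is the product of the spinor kernels modulo the primes dividing $q$. This contains the reduction of $H_0$. Hence $\pi(H_0(q))=P$.
\item By \cite[Theorem~1]{SGV}, the groups $K_0/K_0(q)$ form a family of expanders with respect to a fixed generating set of $K_0$. Hence so do the finite graphs $B_q=K_0(q)\backslash B$.
\end{itemize}

Let $\mu$ be the lazy random walk on $B$ which crosses each available edge with probability $1/(6|L|)$, where $|L|$ counts vertices. Let $\psi$ be a function from the vertices of $B_q$ to an $L^p$ space, with $2\leq p\leq p_0$. Let $\bar\psi$ be its mean, and let $d\psi$ be its difference function on oriented edges. Norms of functions on finite sets will always be $p$-th power means. The operator $\psi\mapsto\mu^k\psi-\bar\psi$ has exponentially small norm on $\ell^2$ and norm at most $2$ on $\ell^\infty$. By interpolation and Fubini's theorem, there are numbers $\epsilon_k\to0$ and $C$, independent of $q$ and $p$, with
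\begin{equation}\label{eq:mix}
\norm{\mu^k\psi-\bar\psi}\leq\epsilon_k\norm{\psi-\bar\psi},\qquad \norm{\psi-\bar\psi}\leq C\norm{d\psi}.
\end{equation}
The second inequality follows from the first and from $\norm{\psi-\mu^k\psi}\leq k\norm{d\psi}$. Let $e_0$ be the number of oriented edges of $K_0\backslash B$, and fix $k$ with
\begin{equation}\label{eq:k}
4e_0C\epsilon_k\leq\tfrac12 .
\end{equation}

\begin{lem}\label{lem:behind}
Let $e=(u,ua)$ be an oriented edge of $B$, with $a\in A_s$. There is a vertex $e^*$ of $B$ such that, for all $z$ within distance $k$ of $e^*$, no reduced word for $u^{-1}z$ begins with a syllable of $A_s$.
\end{lem}

\begin{proof}
Take two further vertices $s',s''$ of the same type as $s$. The limit set of $K_0$ is all of $\partial W_0$, since $K_0$ is infinite and normal in $H_0$. Choose $e^*\in K_0$ close to the endpoint of the ray $u(\alpha_{s'}\alpha_{s''})^\infty$. A geodesic from $u$ to $z$ then passes near a distant point of this ray. So some reduced word for $u^{-1}z$ begins with $\alpha_{s'}$. As $s$ and $s'$ are not adjacent, none begins in $A_s$.
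\end{proof}

Choose the vertices $e^*$ equivariantly under $K_0$. Fix $r\geq3|L|+2$ which exceeds all the resulting lengths $|u^{-1}z|$ by at least $3$.

Now let $q$ be a large prime. Put $H=H_0(q)$ and $\cC_q=H\backslash W_0$. Let $W^t\subset W_0$ be generated by the syllables of type other than $t$, and for $x\in\cC_q$ let $\nu_t(x)$ be the orbit $xW^t$. The subgroup $W^t$ is the stabilizer of an integral vector in the dual of the Tits representation \cite[Appendix~D]{Davis}. If $\nu_t(xw)=\nu_t(x)$, then $w$ fixes this vector mod $q$. So for large $q$:
\begin{equation}\label{eq:sep}
\text{if }|w|\leq r\text{ and }\nu_t(xw)=\nu_t(x),\text{ then }w\in W^t .
\end{equation}

\subsection{Sheets}
Identify the orbits $\nu_1(x)$ and $\nu_2(x)$, with the two types kept separate, with distinct elements of a finite field $F$ of characteristic $2$. Let $W$ be the graph product over $L$ of the groups $A_s\times F$, and let $\rho:W\to W_0$ be the projection. Like $W_0$, the group $W$ is hyperbolic. It acts transitively on
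\[
\cC=\cC_q\times F^2,
\]
where at a vertex of type $t$ the factor $F$ translates the $t$-th coordinate in $F^2$. Let $\Gamma$ be the stabilizer of $(H,0,0)$, so that $\rho(\Gamma)=H$. It acts freely on the Davis realization of the building of $W$, which is contractible and $2$-dimensional \cite[Chapter~18]{Davis}. The complex $X(\cC)$ is defined as before, and Lemma~\ref{lem:conn} holds for it with the same proof.

For each polynomial $f$ over $F$ of degree less than $r$, define
\[
\iota_f:\cC_q\to\cC,\qquad \iota_f(x)=\big(x,\ f(\nu_1(x)),\ f(\nu_2(x))\big).
\]
A syllable of type $t$ changes only $\nu_t$. So $\iota_f$ extends to a cellular section of the projection $X(\cC)\to X(\cC_q)$. Its lifts to the universal cover give sections $\Sigma:W_0\to W$ of $\rho$. We call these sections, and also their images, the \emph{sheets} of $f$. They carry reduced words to reduced words.

The group $\Gamma$ permutes the sheets of $f$ transitively. Let $H_f$ be the stabilizer of one of them. Then $\rho:H_f\to H$ is an isomorphism. So $H_f$ is a retract of $\Gamma$, and hence quasiconvex.

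We will use the two basic properties of Reed--Solomon codes. The values of a uniformly chosen $f$ at any $r$ points are independent and uniform, and they determine $f$.

\begin{lem}\label{lem:malnormal}
The family $(H_f)$ is malnormal.
\end{lem}

\begin{proof}
Let $g\neq1$ stabilize a sheet $\Sigma$ of $f$ and a sheet $\Sigma'$ of $f'$. We must show that $f=f'$ and $\Sigma=\Sigma'$.

If a step of a geodesic in $W$ uses a syllable at $s$ and ends at $y$, say that it enters the \emph{sector} $(s,yW_{\lk(s)})$. Here $W_{\lk(s)}$ is generated by the groups at the neighbours of $s$. By the normal form theorem, the sectors entered by a geodesic are distinct and depend only on its ends. Moving one end by a syllable removes at most one of them. If $s$ has type $t$, then $\nu_t$ and the $t$-th coordinate in $F^2$ are constant on the sector.

Take $y\in\Sigma$ and $y'\in\Sigma'$. Join $y$ to $g^jy$ by a geodesic in $\Sigma$, and $y'$ to $g^jy'$ by a geodesic in $\Sigma'$. All but at most $2|y^{-1}y'|$ sectors of the first are sectors of the second. So for large $j$, some $r$ consecutive steps of the first geodesic enter shared sectors. At each of these steps, $f$ and $f'$ agree on the relevant $\nu_t$. These $r$ points are distinct by \eqref{eq:sep}, so $f=f'$.

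We can now write $\Sigma'=g_0\Sigma$ with $g_0\in\Gamma\cap\ker\rho$. The elements $g$ and $g_0^{-1}gg_0$ both stabilize $\Sigma$ and have the same image under $\rho$, so they are equal. The centralizer of $g$ in $\Gamma$ is infinite cyclic, and $\rho$ is injective on it because $\rho(g)$ has infinite order. So $g_0=1$.
\end{proof}

Finally let $H'=H_0(qq')$ and $K=K_0(qq')$, where $q'$ is another large prime. Then $\pi(H')=P$, and $H'$ misses any given finite subset of $H\setminus\{1\}$ once $q'$ is large. Define $\bar\Gamma$ as in Proposition~\ref{prop:B}, and let $N$ be the kernel of $\bar\Gamma\to P$. The next two lemmas complete the proof of that proposition.

\subsection{Finite presentability}

\begin{lem}
$N$ is finitely presented.
\end{lem}

\begin{proof}
Put $X=X(\cC)$ and $X'=X(H'\backslash W_0)$. Each $\iota_f$ gives a map $X'\to X$ which preserves states and is injective on cells. For $A\subset\Omega$, form a finite complex $Z[A]$ from $X[A]$ by attaching a cone on $X'[A]$ along each of these maps. The homotopy colimit $Z$ of the $Z[\Omega_\sigma]$ is equivalent to the double mapping cylinder of
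\[
X\leftarrow\bigsqcup\nolimits_fX'\to\bigsqcup\nolimits_fY .
\]
Since $\pi_1X'\to P$ is onto with kernel $K$, we have $\pi_1Z=\bar\Gamma$. The map $Z\to Y$ has a section, so it is onto on $\pi_2$. By Lemma~\ref{lem:fibre}(2) and the argument giving \eqref{eq:local}, it is enough to show that $Z[A]\to Z[A']$ is $2$-connected for each descending pair $(A',A)$.

Number the elements of $F$ by a bijection $i\mapsto|i|$ onto $\{0,\dots,|F|-1\}$ with $|0|=0$. Order the vertices $(x,i,j)$ of $X[A']$ by $h$, then by the \emph{weight} $|i|+|j|$, then arbitrarily. Add each vertex $y=(x,i,j)$ together with its preimages $y'$ in all the copies of $X'$. Up to homotopy this cones off the space
\[
D\cup\bigcup\nolimits_{y'}\operatorname{Cone}(D_{y'}),
\]
where $D$ and $D_{y'}$ are the descending links of $y$ and $y'$. These are all connected by Lemma~\ref{lem:conn}. So this space is simply connected as soon as one of the maps $D_{y'}\to D$ is a homotopy equivalence.

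For $s$ of type $1$, the germs at $y$ over $s$ lead to the vertices $(xa,i',j)\neq y$ with $a\in A_s$. Call such a germ \emph{low} if $a\neq1$ and $i'=0$. Define
\[
\lambda(xa,i',j)=\begin{cases}(xa,0,j)&\text{if }a\neq1,\\ (x\alpha'_s,0,j)&\text{if }a=1.\end{cases}
\]
Make the symmetric definitions for type $2$, and put $\lambda(y)=y$.

By \eqref{eq:sep} and the choice of $r$, there is an $f$ with $\iota_f(x)=y$ and with $f(\nu_t(xa))=0$ for each syllable $a$ of each type $t$. For a preimage $y'$ of $y$ under this $f$, the link $D_{y'}$ maps isomorphically onto the subcomplex of $D$ spanned by the low germs. We show that $\lambda$ is a retraction onto this subcomplex which is contiguous to the identity.

Let $S\times T$ be a cell of $X[A']$ with last vertex $y$, where $S$ and $T$ are simplices through $y$ of types $1$ and $2$. We must check that $(S\cup\lambda S)\times(T\cup\lambda T)$ is also such a cell. A new vertex $z'$ comes from a vertex $z\neq y$ of $S\times T$ by applying $\lambda$ in one or both factors. It has the same state as $z$, and no larger weight. So it precedes $y$, except perhaps when $h(z)=h(y)$ and the weight has not dropped.

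In that case $\lambda$ has changed a factor, say the first, of the form $(x,0,j)$, with $i\neq0$. Write $z=(x',0,j')$. The vertex $(x',i,j')$ of $T$ has the same state as $z$ and does not come after $y$, so $|j'|\leq|j|$. The weight of $z'$ is then $|j'|<|i|+|j|$, and again $z'$ precedes $y$.
\end{proof}

\subsection{Fixed points}

\begin{lem}
$N$ has $FL^p$ for $2\leq p\leq p_0$.
\end{lem}

\begin{proof}
Let $N$ act by affine isometries on an $L^p$ space, and let $\hat N=\ker(\Gamma\to P)$ act through $N$. Let $\hat B$ be the graph on the vertices of $W$ lying over $B$, with the edges that project to edges of $B$.

This graph is connected. Indeed, by Lemmas~\ref{lem:conn} and~\ref{lem:fibre}(1), the components of the set of elements with state in $\Omega_{a_0}$ are permuted simply transitively by $P$, both in $W$ and in $W_0$. So just one component lies over $B$. An edge at $s$ collapsed by $\rho$ can be replaced by two edges over $\alpha'_s$.

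The group $\hat N$ acts freely on $\hat B$ with finite quotient. Let $\phi$ be an equivariant map from the vertices of $\hat B$ to the $L^p$ space. We take means over $\hat N\backslash\hat B$. We will construct an equivariant map $\phi'$ with
\begin{equation}\label{eq:contract}
\norm{\phi'-\phi}\leq C\norm{d\phi},\qquad\norm{d\phi'}\leq\tfrac12\norm{d\phi}.
\end{equation}
The iterates then converge to a constant equivariant map, whose value is a fixed point.

For a sheet $\Sigma$, the function $\psi_\Sigma=\phi\circ\Sigma$ on $B$ is $K$-invariant, because the conjugates of the $K_f$ act trivially. So it is a function on the finite graph $B_{qq'}$. Let $m(\Sigma)$ be its mean. For an oriented edge $e$ of $B$, put
\[
m_e(\Sigma)=(\mu^k\psi_\Sigma)(e^*).
\]
Both quantities are $\hat N$-equivariant. Write $\E[\,\cdot\mid y]$ and $\E[\,\cdot\mid y,y']$ for the uniform averages over the sheets through a vertex $y$ and through an edge $(y,y')$, each sheet being counted together with its polynomial. Define
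\[
\phi'(y)=\E[m\mid y].
\]

An edge of $\hat N\backslash\hat B$ over a given edge of $B_q$ is specified by three elements of $F$. So if $f$ and an oriented edge of $B_{qq'}$ are chosen uniformly, the image edge in $\hat N\backslash\hat B$ is uniform. The same holds for vertices. In particular, taking one sheet $\Sigma$ for each $f$, the average of $\norm{d\psi_\Sigma}^p$ is $\norm{d\phi}^p$. The first inequality of \eqref{eq:contract} now follows from \eqref{eq:mix} and Jensen's inequality.

The map $e\mapsto e^*$ from oriented edges to vertices of $B_{qq'}$ is at most $e_0$-to-one. So by \eqref{eq:mix}, the $p$-th power mean of $\norm{m-m_e}$ over $f$ and $e$ is at most
\begin{equation}\label{eq:error}
e_0C\epsilon_k\norm{d\phi}.
\end{equation}

Let $(y,y')$ be an edge of $\hat B$ over $e=(u,ua)$, where $a$ has type $t$, and let $x$ be the image of $u$ in $\cC_q$. We claim that
\begin{equation}\label{eq:indep}
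\E[m_e\mid y,y']=\E[m_e\mid y].
\end{equation}
Requiring a sheet to contain $y$ prescribes $f$ at $\nu_1(x)$ and $\nu_2(x)$. Requiring it to contain $y'$ as well prescribes $f$ at $\nu_t(xa)$. Now $m_e(\Sigma)$ is a fixed convex combination of the vectors $\phi(\Sigma(z))$, with $z$ within distance $k$ of $e^*$. For each such $z$, the vertex $\Sigma(z)$ is determined by $y$ and by one value of $f$ for each step of a geodesic from $u$ to $z$. There are at most $r-3$ steps. A step of type $t$ uses the point $\nu_t(xw)$, for a prefix $w$ of $u^{-1}z$. By Lemma~\ref{lem:behind} the word $a^{-1}w$ is reduced, so it does not lie in $W^t$. By \eqref{eq:sep}, none of the points used is $\nu_t(xa)$. Since values at $r$ points are independent, $\Sigma(z)$ has the same law under both conditions. This proves \eqref{eq:indep}.

It follows that
\[
\E[m\mid y,y']-\phi'(y)=\E[m-m_e\mid y,y']-\E[m-m_e\mid y].
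\]
By Jensen's inequality, each term on the right has $p$-th power mean, over the edges $(y,y')$, at most \eqref{eq:error}. The reversed edge compares the same vector $\E[m\mid y,y']$ with $\phi'(y')$. Hence $\norm{d\phi'}\leq4e_0C\epsilon_k\norm{d\phi}$, and \eqref{eq:k} gives the second inequality of \eqref{eq:contract}.
\end{proof}

\section{Problems}

Let $n\geq3$. Is every group of type $F_{n+1}$ the quotient of a hyperbolic group by a Kazhdan subgroup of type $F_n$? We have proved this only for $n=2$. Our method would need, in place of $L$, flag complexes without induced squares whose descending links are highly acyclic.

Can the kernel in Theorem~\ref{thm:main} be a quotient of any prescribed non-elementary hyperbolic group, as in \cite{BO}?

Can the group $G$ in Theorem~\ref{thm:main} be residually finite?

\begin{thebibliography}{BFGM07}

\bibitem[Ago13]{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).

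\bibitem[BFGM07]{BFGM} U.~Bader, A.~Furman, T.~Gelander, N.~Monod, \emph{Property (T) and rigidity for actions on Banach spaces}, Acta Math. 198 (2007).

\bibitem[BM26]{BM} L.~Bartholdi, R.~Mikhailov, \emph{Every countable group embeds in a group of type $FP_n$}, arXiv:2609.37562.

\bibitem[BO08]{BO} I.~Belegradek, D.~Osin, \emph{Rips construction and Kazhdan property (T)}, Groups Geom. Dyn. 2 (2008).

\bibitem[BH04]{BdlH} Y.~Benoist, P.~de la Harpe, \emph{Adh\'erence de Zariski des groupes de Coxeter}, Compos. Math. 140 (2004).

\bibitem[BB97]{BB} M.~Bestvina, N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem[Bow12]{Bowditch} B.~Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

\bibitem[Bra99]{Brady} N.~Brady, \emph{Branched coverings of cubical complexes and subgroups of hyperbolic groups}, J. London Math. Soc. 60 (1999).

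\bibitem[CIOS23]{CIOS} I.~Chifan, A.~Ioana, D.~Osin, B.~Sun, \emph{Small cancellation and outer automorphisms of Kazhdan groups acting on hyperbolic spaces}, arXiv:2304.07455.

\bibitem[Cor07]{Cornulier} Y.~de Cornulier, \emph{Finitely presentable, non-Hopfian groups with Kazhdan's property (T) and infinite outer automorphism group}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem[Dav08]{Davis} M.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.

\bibitem[Gen19]{Genevois} A.~Genevois, \emph{Hyperbolicities in CAT(0) cube complexes}, Enseign. Math. 65 (2019).

\bibitem[Geo08]{Geoghegan} R.~Geoghegan, \emph{Topological methods in group theory}, Springer, 2008.

\bibitem[Ger96]{Gersten} S.~Gersten, \emph{Subgroups of word hyperbolic groups in dimension 2}, J. London Math. Soc. 54 (1996).

\bibitem[Gro03]{Gromov} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).

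\bibitem[HW08]{HW} F.~Haglund, D.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[IMN26]{IMN} G.~Italiano, M.~Migliorini, A.~Ng, \emph{Improved algebraic fibrations of high-dimensional hyperbolic groups}, arXiv:2606.05091.

\bibitem[JNW21]{JNW} K.~Jankiewicz, S.~Norin, D.~Wise, \emph{Virtually fibering right-angled Coxeter groups}, J. Inst. Math. Jussieu 20 (2021).

\bibitem[KL23]{KLI} R.~Kropholler, C.~Llosa Isenrich, \emph{Finitely presented kernels of homomorphisms from hyperbolic groups onto free abelian groups}, preprint, 2023.

\bibitem[LP24]{LIP} C.~Llosa Isenrich, P.~Py, \emph{Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices}, Invent. Math. 235 (2024).

\bibitem[LPS88]{LPS} A.~Lubotzky, R.~Phillips, P.~Sarnak, \emph{Ramanujan graphs}, Combinatorica 8 (1988).

\bibitem[Mar82]{Margulis} G.~Margulis, \emph{Explicit constructions of graphs without short cycles and low density codes}, Combinatorica 2 (1982).

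\bibitem[NS11]{NS} A.~Naor, L.~Silberman, \emph{Poincar\'e inequalities, embeddings, and wild groups}, Compos. Math. 147 (2011).

\bibitem[Nor87]{Nori} M.~Nori, \emph{On subgroups of $GL_n(\mathbb F_p)$}, Invent. Math. 88 (1987).

\bibitem[OW07]{OW} Y.~Ollivier, D.~Wise, \emph{Kazhdan groups with infinite outer automorphism group}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[Osi07]{Osin} D.~Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).

\bibitem[Pau91]{Paulin} F.~Paulin, \emph{Outer automorphisms of hyperbolic groups and small actions on $\mathbb R$-trees}, in Arboreal group theory, Springer, 1991.

\bibitem[PS24]{PS} N.~Petrosyan, B.~Sun, \emph{$L^2$-Betti numbers of Dehn fillings}, arXiv:2412.16090.

\bibitem[Qui73]{Quillen} D.~Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[Rip82]{Rips} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

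\bibitem[SV12]{SGV} A.~Salehi Golsefidy, P.~Varj\'u, \emph{Expansion in perfect groups}, Geom. Funct. Anal. 22 (2012).

\bibitem[Sil03]{Silberman} L.~Silberman, \emph{Addendum to ``Random walk in random groups'' by M.~Gromov}, Geom. Funct. Anal. 13 (2003).

\bibitem[Sun20]{Sun} B.~Sun, \emph{Cohomology of group theoretic Dehn fillings I: Cohen--Lyndon type theorems}, J. Algebra 542 (2020).

\bibitem[Yu05]{Yu} G.~Yu, \emph{Hyperbolic groups admit proper affine isometric actions on $\ell^p$-spaces}, Geom. Funct. Anal. 15 (2005).

\end{thebibliography}

\end{document}
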